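\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[bookmarks=false]{hyperref}

\numberwithin{equation}{section}

{\theoremstyle{definition}\newtheorem{definition}{Definition}[section]}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\rL}{\mathord{\text{\rm L}}}
\newcommand{\actson}{\curvearrowright}
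\newcommand{\id}{\mathord{\operatorname{id}}}
\newcommand{\vphi}{\varphi}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\ot}{\otimes}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\otalg}{\otimes_{\text{\rm alg}}}
\newcommand{\otmin}{\otimes_{\text{\rm min}}}
\newcommand{\op}{^{\text{\rm op}}}
\newcommand{\Mtil}{\widetilde{M}}
\newcommand{\cNtil}{\widetilde{\mathcal{N}}}
\newcommand{\betti}{\beta_1^{(2)}}
\newcommand{\mult}{\mathord{\text{\rm m}}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\dom}{\operatorname{dom}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\begin{center}
{\LARGE\bf\boldmath The first $\ell^2$-Betti number and the uniqueness of \vspace{0.5ex}\\ the Cartan decomposition of a II$_1$ factor}
\end{center}
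\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
Let $\Gamma$ be a countable group with positive first $\ell^2$-Betti number. We show that the II$_1$ factor of any free ergodic probability measure preserving action of $\Gamma$ has exactly one Cartan subalgebra up to unitary conjugacy. This is the degree one case of a conjecture of Popa and Vaes. We prove the same result for arbitrary ergodic measure preserving equivalence relations with positive first $\ell^2$-Betti number, so that this number is an isomorphism invariant of II$_1$ factors having a Cartan subalgebra. Neither a rigid subgroup nor an approximation property is needed. Their role is taken over by an operator inequality for the completely positive semigroup of a $1$-cocycle into the regular representation.
\end{abstract}

\section{Introduction and main results}

A von Neumann subalgebra of a II$_1$ factor $M$ is called regular if its normalizing unitaries generate $M$, and is called a Cartan subalgebra if it is moreover maximal abelian. The basic example is $\rL^\infty(X) \subset \rL^\infty(X) \rtimes \Gamma$, where $\Gamma \actson (X,\mu)$ is a free ergodic probability measure preserving (pmp) action. Cartan subalgebras of this form are said to be of group measure space type. By \cite{FM75} a Cartan inclusion amounts to a countable pmp equivalence relation together with a $2$-cocycle. So when $M$ has only one Cartan subalgebra up to unitary conjugacy, every invariant of the equivalence relation becomes an invariant of $M$. Following \cite{PV11}, a group $\Gamma$ is called \emph{Cartan-rigid} if this uniqueness holds for all its free ergodic pmp actions.

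Ozawa and Popa \cite{OP07,OP08} found the first II$_1$ factors with a unique Cartan subalgebra up to unitary conjugacy, among them the crossed products by profinite actions of free groups. For arbitrary actions, the first results only concerned Cartan subalgebras of group measure space type. They were obtained by Popa and Vaes \cite{PV09} for certain amalgamated free products, and by Chifan and Peterson \cite{CP10} for groups having both an unbounded $1$-cocycle into a mixing representation and a nonamenable subgroup with the relative property (T). Vaes \cite{Va10} unified these theorems by allowing representations that are mixing relative to a family of subgroups. In all of them the cocycle is played against a rigid part of $\Gamma$, which is either a subgroup with (relative) property (T) or a pair of commuting nonamenable subgroups.

The most prominent groups with such a cocycle are those with $\betti(\Gamma) > 0$. They are precisely the nonamenable groups with an unbounded $1$-cocycle into the regular representation, see \cite{PT07}. For these groups Ioana \cite{Io11a,Io11b} proved the uniqueness of the group measure space Cartan subalgebra when the action is rigid or compact. Popa and Vaes \cite{PV11} showed that \emph{weakly amenable} groups with $\betti(\Gamma) > 0$ are Cartan-rigid, and they conjectured that every group with a nonzero $\ell^2$-Betti number is Cartan-rigid. They also proved Cartan-rigidity for nonelementary hyperbolic groups \cite{PV12}. Building on \cite{PV11}, Ioana \cite{Io12} and Dabrowski and Ioana \cite{DI12} treated large classes of amalgamated free products, of HNN extensions and of groups with a cocycle whose values are finitely supported. To our knowledge, it remained open whether $\betti(\Gamma) > 0$ alone suffices, even for Cartan subalgebras of group measure space type.

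In this paper we prove that it does.

\subsection*{Statements of the main results}

Our main theorem locates all regular amenable subalgebras of a crossed product. The symbol $\prec$ stands for Popa's intertwining relation, recalled in Section \ref{sec.prelim}. Tracial von Neumann algebras are assumed to have a separable predual, and $\betti$ may take the value $+\infty$.

\begin{theorem}\label{thm.main}
Let $\Gamma$ be a countable group and $\Sigma \lhd \Gamma$ a normal subgroup with $\betti(\Gamma/\Sigma) > 0$. Let $\Gamma \actson (B,\tau)$ be any trace preserving action and put $M = B \rtimes \Gamma$. If $p \in M$ is a nonzero projection and $A \subset pMp$ is a regular amenable von Neumann subalgebra, then $A \prec B \rtimes \Sigma$.
\end{theorem}

This is the conclusion of \cite[Theorem 1.2]{Va10} for the family $\cS = \{\Sigma\}$. There, $\Gamma$ must have a rigid part, $\Sigma$ must be amenable or anti-(T), both $A$ and $B$ are of type I, and $pMp$ must be a crossed product of $A$ by a group. None of this is assumed here.

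\begin{theorem}\label{thm.uniquecartan}
Let $\Gamma$ be a countable group with $\betti(\Gamma) > 0$, or a direct product of finitely many such groups. For every free ergodic pmp action $\Gamma \actson (X,\mu)$, all Cartan subalgebras of $\rL^\infty(X) \rtimes \Gamma$ are unitarily conjugate to $\rL^\infty(X)$.
\end{theorem}

The theorem applies for instance to all groups of deficiency at least two, and to the finitely generated torsion groups and simple groups with $\betti > 0$ constructed in \cite{Os08,OT11}.

In fact no free action of a group is needed. We denote by $\betti(\cR)$ Gaboriau's first $\ell^2$-Betti number of a countable pmp equivalence relation \cite{Ga01}.

\begin{theorem}\label{thm.eqrel}
Let $M$ be a II$_1$ factor with a Cartan subalgebra $N$ and associated equivalence relation $\cR$. If $\betti(\cR) > 0$, every Cartan subalgebra of $M$ is unitarily conjugate to $N$.

So for every II$_1$ factor $M$ that has a Cartan subalgebra, the number $\betti(\cR)$ is independent of the choice of the Cartan subalgebra. When it is finite and nonzero, $M$ has trivial fundamental group.
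\end{theorem}

In particular, if arbitrary countable groups $\Gamma$ and $\Lambda$ have free ergodic pmp actions with isomorphic crossed products, then $\betti(\Gamma) = \betti(\Lambda)$.

We also obtain factors without any Cartan subalgebra.

\begin{theorem}\label{thm.nocartan}
Let $\Gamma$ be as in Theorem \ref{thm.uniquecartan} and assume that $\Gamma$ has infinite conjugacy classes. Then $\rL\Gamma$ has no diffuse regular amenable subalgebra. For every II$_1$ factor $B$, the factor $B \ovt \rL\Gamma$ has no Cartan subalgebra.
\end{theorem}

Recall from \cite{OP07} that $M$ is strongly solid if the normalizer of every diffuse amenable subalgebra generates an amenable algebra. For the groups in the next theorem, solidity is due to Peterson \cite{Pe06}, and strong solidity was known under the extra assumption of weak amenability, see \cite{OP08,Si10,PV11}.

\begin{theorem}\label{thm.solid}
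If a countable group $\Gamma$ has a proper $1$-cocycle into a multiple of its regular representation, then $\rL\Gamma$ is strongly solid.
\end{theorem}

Our method is specific to regular representations. It does not reach the general relatively mixing representations of \cite{Va10}, so that Theorem \ref{thm.main} does not formally contain \cite[Theorem 1.2]{Va10}. Apart from the direct products in Theorem \ref{thm.uniquecartan}, we do not settle the conjecture of \cite{PV11} for $\ell^2$-Betti numbers of degree at least two.

\subsection*{Structure of the proofs}

For simplicity take $M = \rL\Gamma$. Let $b : \Gamma \to \ell^2(\Gamma)$ be an unbounded $1$-cocycle and consider the semigroup $\vphi_t(u_g) = \exp(-t\|b(g)\|^2) u_g$. Suppose that $A \subset M$ is a Cartan subalgebra. By a theorem of Peterson \cite{Pe06}, a contradiction arises once we know that $\vphi_t \to \id$ uniformly on the unit ball of $A$.

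\begin{itemize}
\item As $t \to 0$, the states $\Om_t(x \ot a\op) = \tau(\vphi_t(x) a)$ on $M \otmin A\op$ become almost invariant under the normalizer of $A$. The spectral gap argument of \cite{OP07,PV11} yields the required uniform convergence from almost invariant states that are \emph{normal} on $M \ovt A\op$. In those articles normal states are produced by weak amenability. We show that the states $\Om_t$ themselves are normal, except under a projection where the convergence is already uniform. The spectral gap argument is then carried out in Section \ref{sec.gap}.

\item The case $\Gamma = \Z$ suggests why this should be true. There $\vphi_t$ describes a jump process on the circle whose jumps have an absolutely continuous distribution. Whatever the initial law, one jump makes it absolutely continuous. So the singular part of the law at time $t$ is carried by the paths that have not moved at all. Proposition \ref{prop.singular} is a noncommutative form of this remark. It says that the mass of the singular part of $\Om_t$ is at most $(\Om_0(x^{-1}) \, \Om_{2t}(x))^{1/2}$ for positive invertible $x$. If the convergence is nowhere uniform on $A$, this bound can be made arbitrarily small.

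\item Proposition \ref{prop.singular} follows from the main new ingredient of the paper, Theorem \ref{thm.barrier}. If $x$ is a positive invertible element with finite Fourier expansion, there is a constant $C$ such that
$$\vphi_t\bigl( (\vphi_t(x) + 2C\kappa t + S^{-1})^{-1} \bigr) \leq x^{-1}$$
for all positive invertible $S$ with $\tau(S) \leq \kappa$. The same holds with operator coefficients. To prove it, we run the semigroup forwards on one element and backwards on another, and we show that the trace of the inverse of a suitable gap between the two stays below $\kappa$.
\end{itemize}

Theorem \ref{thm.barrier} was suggested by the free dilations of Dabrowski \cite{Da10}, the norm estimates of Biane and Speicher \cite{BS98} and of Lehner \cite{Le99}, and the time reversal technique of Lyons and Zheng \cite{LZ88}. The trace of a resolvent serves as a barrier in a similar way in \cite{BSS09}. The proof given here is direct and uses no result from these articles.

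\section{Intertwining-by-bimodules and relative amenability}\label{sec.prelim}

Let $(M,\tau)$ be a tracial von Neumann algebra, with unit ball $(M)_1$. Let $N \subset M$ and $A \subset pMp$ be von Neumann subalgebras. By the normalizer of $A$ we mean the von Neumann algebra generated by $\{u \in \cU(pMp) \mid uAu^* = A\}$. Following \cite[Theorem 2.1 and Corollary 2.3]{Po03}, we write $A \prec N$ if there is no sequence $a_n \in \cU(A)$ such that $\|E_N(x a_n y)\|_2 \to 0$ for all $x,y \in M$. We need three known properties of this relation.

\begin{theorem}\label{thm.intertwining}
Let $(M,\tau)$ be a tracial von Neumann algebra.
\begin{enumerate}
\item {\rm\cite[Theorem A.1]{Po01}.} If $A$ and $N$ are Cartan subalgebras of the II$_1$ factor $M$ and $A \prec N$, then $A$ and $N$ are unitarily conjugate.
\item {\rm\cite[Lemma 2.5, Proposition 2.6 and Lemma 2.7]{Va10}.} Assume that $M = B \rtimes \Gamma$ is a factor and that $A \subset M$ is regular. If $\Sigma_1,\ldots,\Sigma_n$ are normal subgroups of $\Gamma$ and $A \prec B \rtimes \Sigma_i$ for all $i$, then $A \prec B \rtimes \bigcap_i \Sigma_i$.
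\item {\rm\cite[Lemma 3.5]{Va07}.} If $A,N \subset M$ are unital and $A \prec N$, then $N' \cap M \prec A' \cap M$.
\end{enumerate}
\end{theorem}

We say that $P \subset pMp$ is \emph{strongly nonamenable relative to $N$} if $p \langle M,e_N \rangle p$ carries no nonzero $P$-central positive functional whose restriction to $pMp$ is normal. Here $\langle M,e_N \rangle$ is the basic construction. This is the negation, on every corner, of the relative amenability of \cite[Definition 2.2]{OP07}. For $N = \C 1$ it holds whenever $P$ has no amenable direct summand.

\section{\boldmath Malleable deformations coming from $1$-cocycles into the regular representation}\label{sec.deform}

\subsection{Groups and equivalence relations}

We treat the following two settings simultaneously.

\begin{itemize}
\item[(G)] $M = B \rtimes \Gamma$ and $N = B \rtimes \Sigma$ for a normal subgroup $\Sigma \lhd \Gamma$. We put $L = \rL(\Gamma/\Sigma)$ and $Z = \C 1$. Every $g \in \Gamma$ defines canonical unitaries $u_g \in M$ and $v_g \in L$.

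\item[(R)] $M$ is a II$_1$ factor with Cartan subalgebra $N = \rL^\infty(X)$. By \cite{FM75} we have $M = \rL_w(\cR)$ for a countable ergodic pmp equivalence relation $\cR$ and a $2$-cocycle $w$. We put $Z = N$ and denote by $L = \rL(\cR)$ the untwisted algebra. We fix a countable subgroup $\Gamma$ of the full group $[\cR]$ that generates $\cR$, with canonical unitaries $u_g \in M$ and $v_g \in L$. An element $\xi \in L$ is a matrix indexed by $\cR$. Its rows $\xi(x)$ belong to $\ell^2([x])$, where $[x]$ is the class of $x$, and $(v_g \xi)(x) = \xi(g^{-1}x)$.
\end{itemize}

In both settings $Z$ is contained in $L$ and in the center of $N$, and the linear span $M_0$ of the spaces $N u_g$ is a weakly dense $*$-subalgebra of $M$. For $\xi \in L$ we write $|\xi|_Z = E_Z(\xi\xi^*)^{1/2}$. We denote by $\Aff(L)$ the algebra of operators affiliated with $L$. We write $\betti$ for $\betti(\Gamma/\Sigma)$, respectively $\betti(\cR)$.

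\begin{definition}
A \emph{cocycle} is a map $b : \Gamma \to L$ such that $b(gh) = b(g) + v_g b(h)$ for all $g,h \in \Gamma$, and such that $z b(g) = 0$ whenever $z \in Z$ is a projection with $z v_g = z$. We call $b$ \emph{inner} if there is a $\xi \in \Aff(L)$ with $b(g) = v_g \xi - \xi$ for all $g \in \Gamma$.
\end{definition}

In setting (G), $b$ is a $1$-cocycle of $\Gamma/\Sigma$ into its regular representation. In setting (R), the formula $b(x,g^{-1}x) = b(g)(x)$ gives well defined vectors $b(x,y) \in \ell^2([x])$ with $b(x,y) + b(y,y') = b(x,y')$. It will be important that the values $b(g)$ are bounded operators. The following lemma uses the approach of Peterson and Thom \cite{PT07}.

\begin{lemma}\label{lem.cocycle}
If $\betti > 0$, there exists a cocycle that is not inner.
\end{lemma}
\begin{proof}
Let $\cA \subset L$ be the linear span of the elements $a v_\theta$, where $a \in Z$ and where $\theta$ runs through $\Gamma/\Sigma$, respectively $[\cR]$. View $Z$ as a left $\cA$-module by $(a v_\theta) \cdot z = a v_\theta z v_\theta^*$. Then
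$$\betti = \dim_L \Tor_1^{\cA}(L,Z) \; .$$
See \cite[Chapter 6]{Lu02} for groups and \cite{Sa03,NR08} for equivalence relations. The kernel $I$ of the map $\cA \to Z : y \mapsto y \cdot 1$ is spanned by the elements $a(v_\theta - 1)$, and $\Tor_1^\cA(L,Z)$ is the kernel of the multiplication map $\iota : L \ot_\cA I \to L$.

Having positive dimension, $\ker \iota$ contains a nonzero finitely generated projective $L$-module. This module has a nonzero $L$-linear map into $L$. The ring $\Aff(L)$ is self-injective and flat over $L$ (see \cite[Section 2]{PT07}), hence injective as an $L$-module. So we find an $L$-linear map $F : L \ot_\cA I \to \Aff(L)$ that does not vanish on $\ker \iota$.

Put $b(g) = F(1 \ot (v_g - 1))$. Since $\Gamma$ is countable, there are projections $e \in L$ of trace arbitrarily close to $1$ such that $b(g) e \in L$ for all $g \in \Gamma$. If the trace is close enough to $1$, also $F(\,\cdot\,)e$ does not vanish on $\ker \iota$. We replace $F$ by this map. Then $b$ takes values in $L$, and is a cocycle by $L$-linearity.

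Suppose that $b(g) = (v_g - 1)\xi$ for all $g \in \Gamma$. For every $\theta$ there are projections $z_k \in Z$ with sum $1$ and elements $g_k \in \Gamma$ such that $z_k v_\theta = z_k v_{g_k}$. Hence $F(1 \ot (v_\theta - 1)) = (v_\theta - 1)\xi$ for all $\theta$. So $F = \iota(\,\cdot\,)\xi$ vanishes on $\ker \iota$, a contradiction.
\end{proof}

\subsection{The Gaussian deformation and its derivation}\label{subsec.gauss}

From here until the end of Section \ref{sec.gap} we fix one of the two settings and a cocycle $b$. We recall the deformation of Sinclair \cite{Si10}, in the form used in \cite[Section 3]{Va10}, and its version for equivalence relations due to Hoff \cite{Ho15}.

For a countable set $I$, equip $\C^I$ with the product of copies of a rotation invariant Gaussian measure. For $\eta \in \ell^2(I)$ define the functions $\gamma(\eta)(\nu) = \sum_i \Re(\eta(i)\overline{\nu(i)})$ and $\om(\eta) = \exp(\mathrm{i}\gamma(\eta))$. We normalize the measure such that $\int \om(\eta) = \exp(-\|\eta\|^2)$.

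In setting (G), put $D = \rL^\infty(\C^{\Gamma/\Sigma})$ and $\Mtil = (D \ovt B) \rtimes \Gamma$. In setting (R), let $D$ be the algebra of bounded measurable functions on $\{(x,\nu) \mid x \in X, \nu \in \C^{[x]}\}$. Lift $\cR$ to the relation $\widetilde{\cR}$ given by $(x,\nu) \sim (y,\nu)$ for $(x,y) \in \cR$, and put $\Mtil = \rL_w(\widetilde{\cR})$. Every $\xi \in L$ defines, row by row in setting (R), a self-adjoint $\gamma(\xi) \in \rL^2(D)$ and a unitary $\om(\xi) \in D$.

In both settings $M \subset \Mtil$, the algebra $D$ commutes with $N$, and
$$\om(\xi + \eta) = \om(\xi)\om(\eta) \; , \qquad u_g \om(\xi) u_g^* = \om(v_g \xi) \; , \qquad E_M(\om(\xi)) = \exp(-|\xi|_Z^2) \; .$$
The elements $\om(\xi) x$ with $\xi \in L$ and $x \in M_0$ span a weakly dense $*$-subalgebra of $\Mtil$. There is a continuous one-parameter group $(\al_t)_{t \in \R}$ of trace preserving automorphisms of $\Mtil$ that fix $N$ and $D$ pointwise and satisfy
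$$\al_t(u_g) = \om(t b(g)) u_g \; .$$
The $M$-$M$-bimodule $\rL^2(\Mtil \ominus M)$ is the one associated with the direct sum of the symmetric tensor powers, of order at least one, of a multiple of the regular representation of $\Gamma/\Sigma$, respectively $\cR$. So by Fell's absorption principle we have an inclusion of $M$-$M$-bimodules
\begin{equation}\label{eq.coarse}
\rL^2(\Mtil \ominus M) \subset \bigl(\rL^2(M) \ot_N \rL^2(M)\bigr)^{\oplus \infty} \; .
\end{equation}

A bounded function $F$ on $\Gamma/\Sigma$, respectively on $\cR$, acts on $\rL^2(M)$ as the Fourier multiplier $\mult_F(a u_g) = F_g \, a u_g$, $a \in N$. Here $F_g \in Z$ is given by $F_g = F(g\Sigma)$, respectively $F_g(x) = F(x,g^{-1}x)$. If $F$ is positive definite, $\mult_F$ is a normal completely positive map on $M$. In the same way, the formula $\Delta(a u_g) = |b(g)|_Z^2 \, a u_g$ defines a positive self-adjoint multiplication operator on $\rL^2(M)$. The maps $\vphi_t = \exp(-t\Delta)$ are unital, trace preserving and completely positive, since $\vphi_{t^2}(x) = E_M(\al_t(x))$. For $x \in M$ we get, as in \cite[Lemma 3.1]{Va10},
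\begin{equation}\label{eq.transversal}
\|\al_t(x) - x\|_2^2 = 2 \langle (1 - e^{-t^2 \Delta})x,x \rangle \leq 2\bigl(\|x\|_2^2 - \|\vphi_{t^2}(x)\|_2^2\bigr) = 2 \|\al_t(x) - E_M(\al_t(x))\|_2^2 \; .
\end{equation}

Put $\cD = M \cap \dom \Delta^{1/2}$. By the first equality in \eqref{eq.transversal} and Stone's theorem, $\cD$ consists of the $x \in M$ for which the limit
$$\delta(x) = \lim_{t \to 0} \frac{\al_t(x) - x}{\sqrt{2}\, t}$$
exists in $\rL^2(\Mtil)$, and $\|\delta(x)\|_2 = \|\Delta^{1/2} x\|_2$. Since the $\al_t$ are automorphisms, $\cD$ is a $*$-algebra and $\delta$ is a $*$-preserving derivation that vanishes on $N$. For the same reason, if $x \in \cD$ is invertible in $M$, then $x^{-1} \in \cD$ and $\delta(x^{-1}) = -x^{-1}\delta(x)x^{-1}$. By polarization,
\begin{equation}\label{eq.parts}
\tau(y \Delta(x)) = \tau(\delta(y)\delta(x)) \quad\text{for all}\;\; y \in \cD \; , \; x \in M \cap \dom \Delta \; .
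\end{equation}

Let now $Q$ be any tracial von Neumann algebra. We put $\cM = M \ovt Q$ and $E = E_N \ot \id$. The previous paragraph applies equally to $\al_t \ot \id$. We keep the notations $\vphi_t$, $\Delta$, $\delta$ and $\cD$ for the resulting objects on $\cM$. Then $\delta$ vanishes on $N \ovt Q$.

\begin{lemma}\label{lem.bound}
For every self-adjoint $x \in M_0 \otalg Q$ there is a constant $C > 0$ such that for all $r \geq 0$ and all positive $R \in \cM$,
$$\|\Delta(\vphi_r(x))\| \leq C \qquad\text{and}\qquad E_\cM\bigl(\delta(\vphi_r(x)) \, R \, \delta(\vphi_r(x))\bigr) \leq C \, \|E(R)\| \; .$$
\end{lemma}
\begin{proof}
The first estimate holds because $\Delta(x) \in M_0 \otalg Q$ and $\Delta$ commutes with $\vphi_r$.

Take $\xi \in L$. Since $E_M(\gamma(\xi)\gamma(\eta)) = 2 \Re E_Z(\xi\eta^*)$, we have
$$E_\cM(\gamma(\xi) R \gamma(\xi)) = 2 (\mult_F \ot \id)(R) \quad\text{with}\quad F_g = \Re E_Z(\xi\xi^* v_g^*) \; .$$
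The map $\|\xi\|^2 E_N - \mult_F$ is the multiplier by the real part of the Fourier coefficients of the positive element $\|\xi\|^2 1 - \xi\xi^* \in L$. This function is positive definite, so that the map is completely positive. Hence
$$E_\cM(\gamma(\xi) R \gamma(\xi)) \leq 2 \|\xi\|^2 E(R) \; .$$
Write $x = \sum_{j=1}^k a_j u_{g_j}$ with $a_j \in N \otalg Q$. Then $\delta(\vphi_r(x)) = \frac{\mathrm{i}}{\sqrt 2} \sum_j \gamma(b(g_j)) w_j$, where $w_j = \vphi_r(a_j u_{g_j})$ has norm at most $\|a_j\|$. This element is self-adjoint. Using $(\sum_j \zeta_j)^* R (\sum_j \zeta_j) \leq k \sum_j \zeta_j^* R \zeta_j$, the second estimate follows with the constant $k \sum_j \|a_j\|^2 \|b(g_j)\|^2$.
\end{proof}

\subsection{Subsets on which the deformation is uniform}

We call a norm bounded subset $\cV \subset M$ \emph{rigid} if $\sup_{x \in \cV} \|\al_t(x) - x\|_2 \to 0$ as $t \to 0$. Finite sums of rigid sets are rigid. If $\cV$ is rigid, so is $x \cV y$ for all $x,y \in M$. A bounded set that can be approximated in $\|\cdot\|_2$, uniformly and arbitrarily well, by rigid sets is rigid.

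The next lemma is a variant of results in \cite[Section 3]{Va10}. Its last part goes back to \cite[Theorem 4.5]{Pe06}. We include a proof that covers both settings.

\begin{lemma}\label{lem.rigid}
Let $A \subset pMp$ be a von Neumann subalgebra with normalizer $P$.
\begin{enumerate}
\item There is a largest projection $q \in pMp$ such that $(A)_1 q$ is rigid. It belongs to $\cZ(P)$.
\item If $q = 0$ and $t > 0$, then $0$ lies in the $\|\cdot\|_2$-closed convex hull of $\{\al_t(a) a^* \mid a \in \cU(A)\}$.
\item If $q = p$ and $A \not\prec N$, then $(P)_1$ is rigid.
\end{enumerate}
\end{lemma}
\begin{proof}
Denote by $\cG$ the group of unitaries in $pMp$ that normalize $A$.

1. The $h \in pMp$ for which $(A)_1 h$ is rigid form a right ideal of $pMp$ that is closed in $\|\cdot\|_2$. So it equals $qMp$ for a projection $q$. The ideal is invariant under left multiplication by $u \in \cG$, because $(A)_1 u h = u (A)_1 h$. Hence $q \in P' \cap pMp$. Since $A' \cap pMp \subset P$, we get $q \in \cZ(P)$.

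2. Let $v \in \Mtil p$ be the element of minimal $\|\cdot\|_2$ in the closed convex hull. Then $\al_t(a) v = va$ for all $a \in A$. With $h = E_M(v^*v)$ we get
$$a h = E_M(v^* \al_t(a) v) \quad\text{for all}\;\; a \in A \; .$$
We claim that $(A)_1 h$ is rigid. By the proof of 1, the claim gives $h = 0$ and hence $v = 0$.

Approximating $v$ by means of the Kaplansky density theorem, it suffices to prove for $\xi,\eta \in L$ that the contraction $a \mapsto E_M(\om(\xi)\al_t(a)\om(\eta))$ maps $(M)_1$ to a rigid set. This map is the multiplier $\mult_F$ with
$$F_g = \exp(-|\xi + t b(g) + v_g \eta|_Z^2) \; .$$
As $|\xi + v_g\eta|_Z \leq \|\xi\| + \|\eta\|$, the elements $|b(g)|_Z F_g$ are uniformly bounded. So $\|\Delta^{1/2}\mult_F(a)\|_2$ is bounded for $a \in (M)_1$, and the claim follows from \eqref{eq.transversal}.

3. Take $a_n \in \cU(A)$ with $\|E_N(x a_n y)\|_2 \to 0$ for all $x,y \in M$. Checking on elementary tensors in \eqref{eq.coarse}, we see that
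$$\sup_{d \in (M)_1} |\langle a_n \zeta d,\zeta \rangle| \to 0 \quad\text{for every}\;\; \zeta \in \rL^2(\Mtil \ominus M) \; .$$
Put $\eps_t = \sup_{a \in (A)_1} \|\al_t(a) - a\|_2$. Let $u \in \cG$ and $\zeta = \al_t(u) - E_M(\al_t(u))$. We have $u = a_n u d_n$ with $d_n = u^* a_n^* u \in \cU(A)$. Therefore $\|\zeta - a_n \zeta d_n\|_2 \leq 2\eps_t$, and letting $n \to \infty$ gives $\|\zeta\|_2 \leq 2\eps_t$. By \eqref{eq.transversal}, $\|\al_t(u) - u\|_2 \leq 3\eps_t$.

The element $v$ of minimal $\|\cdot\|_2$ in the closed convex hull of $\{\al_t(u)u^* \mid u \in \cG\}$ then satisfies $\|v - p\|_2 \leq 3\eps_t$ and $\al_t(x) v = vx$ for all $x \in P$. For $x \in (P)_1$ we obtain
$$\|\al_t(x) - x\|_2 \leq \|\al_t(p) - v\|_2 + \|v - p\|_2 \leq 7\eps_t \; . \qedhere$$
\end{proof}

\begin{lemma}\label{lem.notrigid}
Assume that $\betti > 0$ and that $b$ is not inner. Let $p \in M$ be a nonzero projection. Then $pMp$ is strongly nonamenable relative to $N$, and $(pMp)_1$ is not rigid.
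\end{lemma}
\begin{proof}
Let $z_k$ be the spectral projection of the center valued trace of $p$ for the interval $[1/k,1]$. Then $p z_k \to p$, and we can write $z_k = \sum_{j=1}^k w_j w_j^*$ with $w_j \in z_k M p$.

Let $\Phi$ be a nonzero $pMp$-central positive functional on $p\langle M,e_N \rangle p$ that is normal on $pMp$. The positive functional $T \mapsto \sum_j \Phi(w_j^* T w_j)$ on $\langle M,e_N\rangle$ is $M$-central and normal on $M$. It takes the value $\Phi(pz_k)$ at $p$, so it is nonzero for large $k$. Restricting it to the multiplication operators $\ell^\infty(\Gamma/\Sigma)$, respectively $\rL^\infty(\cR)$, shows that $\Gamma/\Sigma$, respectively $\cR$, is amenable. Then $\betti = 0$ by \cite{CG85,CFW81,Ga01}, a contradiction.

Next assume that $(pMp)_1$ is rigid, and take $k$ such that $z = z_k \neq 0$. Since $xz = \sum_{i,j} w_i (w_i^* x w_j) w_j^*$, the set $(M)_1 z$ is rigid. In setting (G) we have
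$$\|(\al_t(u_g) - u_g) z\|_2^2 = 2\tau(z) \bigl(1 - \exp(-t^2 \|b(g)\|_2^2)\bigr) \; .$$
So $b$ is bounded in $\ell^2(\Gamma/\Sigma)$ and therefore inner, a contradiction.

In setting (R) we have $z = 1$. Fix $t > 0$ such that $\|\om(tb(g)) - 1\|_2 \leq 1/2$ for all $g \in \Gamma$. The element $f \in D$ of minimal $\|\cdot\|_2$ in the closed convex hull of these unitaries is nonzero and satisfies $f = \om(tb(g)) u_g f u_g^*$. Writing $f_x = f(x,\,\cdot\,)$, this says that $f_x = \om(t b(x,y)) f_y$ for a.e.\ $(x,y) \in \cR$. By ergodicity, $f_x \neq 0$ a.e.

Define $h_x(\eta) = |\langle f_x,\om(t\eta)\rangle|$ for $\eta \in \ell^2([x])$. The functions $\om(t\eta)$ are total in $\rL^2(\C^{[x]})$ and tend weakly to zero as $\|\eta\| \to \infty$. So $K_x = \{\eta \mid h_x(\eta) > \frac12 \sup h_x\}$ is a measurable field of nonempty bounded open sets. It satisfies $K_x = K_y + b(x,y)$. The circumcenters $\xi(x)$ of $K_x$ thus satisfy $b(x,y) = \xi(x) - \xi(y)$. After division by the function $1 + \|\xi(x)\|$, the section $\xi$ belongs to $\rL^2(L)$. Hence $\xi \in \Aff(L)$ and $b$ is inner, again a contradiction.
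\end{proof}

\section{An operator inequality for the semigroup}\label{sec.barrier}

As in paragraph \ref{subsec.gauss}, $Q$ is a tracial von Neumann algebra, $\cM = M \ovt Q$ and $E = E_N \ot \id$.

\begin{theorem}\label{thm.barrier}
Let $x \in M_0 \otalg Q$ be positive and invertible in $\cM$, and let $C$ be the constant given by Lemma \ref{lem.bound}. Let $t,\kappa > 0$. For every positive invertible $S \in \cM$ with $E(S) \leq \kappa$, we have
$$\vphi_t\Bigl( \bigl(\vphi_t(x) + 2C\kappa t + S^{-1}\bigr)^{-1} \Bigr) \leq x^{-1} \; .$$
\end{theorem}

For the rest of the section we fix $x$, $t$ and $\kappa$. We put
$$y_s = \vphi_{t-s}(x) + 2C\kappa(t-s) \quad\text{for}\;\; 0 \leq s \leq t \; , \qquad\text{so that}\quad \frac{d}{ds} y_s = \Delta(y_s) - 2C\kappa \; .$$
Choose $\rho, K > 0$ such that $\rho \leq y_s \leq K - 1$ for all $s$.

If $T \in \cD$ is invertible and $Y \in \cD$, the Leibniz rule and the formula $\delta(T^{-1}) = -T^{-1}\delta(T)T^{-1}$ give
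\begin{equation}\label{eq.inverse}
-\tau\bigl(\delta(TYT)\,\delta(T^{-1})\bigr) = \tau\bigl(\delta(Y)\delta(T)\bigr) + 2\tau\bigl(Y \, \delta(T) T^{-1} \delta(T)\bigr) \; .
\end{equation}
We deduce two lemmas from this identity.

\begin{lemma}\label{lem.potential}
Let $[s_0,s_1] \subset [0,t]$ and let $V \in \cM$ be positive and invertible. Put $V_s = \vphi_{s-s_0}(V)$ and $W_s = V_s^{-1} - y_s$. Assume that there is a $\theta > 0$ such that $W_s \geq \theta$ for all $s \in [s_0,s_1]$. If $E(W_{s_0}^{-1}) \leq \kappa$, then $E(W_s^{-1}) \leq \kappa$ for all $s \in [s_0,s_1]$.
\end{lemma}
\begin{proof}
Write $T_s = V_s^{-1}$ and $R_s = W_s^{-1}$. These elements are uniformly bounded. The path $V_s$ is $\|\cdot\|_2$-continuous. For $s > s_0$ it lies in $\dom \Delta$ and is continuously differentiable in $\|\cdot\|_2$, with derivative $-\Delta(V_s)$. Hence $T_s$, $W_s$ and $R_s$ are $\|\cdot\|_2$-continuous, and for $s > s_0$ they lie in $\cD$ and are differentiable. From now on we drop the index $s$. We have
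$$\frac{d}{ds} R = -R \bigl( T \Delta(V) T - \Delta(y) + 2C\kappa \bigr) R \; .$$
Fix a positive $a \in N \ovt Q$ and put $Y = RaR \geq 0$. By \eqref{eq.parts} and \eqref{eq.inverse},
\begin{align*}
\frac{d}{ds}\tau(aR) &= -\tau\bigl(\delta(TYT)\delta(V)\bigr) + \tau\bigl(\delta(Y)\delta(y)\bigr) - 2C\kappa\,\tau(Y) \\
&= \tau\bigl(\delta(Y)\,\delta(T + y)\bigr) + 2\tau\bigl(Y\delta(T)V\delta(T)\bigr) - 2C\kappa\,\tau(Y) \; .
\end{align*}
Since $\delta(a) = 0$, we have $\delta(Y) = -R\,\delta(T-y)\,Y - Y\,\delta(T-y)\,R$. The mixed terms cancel in
\begin{align*}
\tau\bigl(\delta(Y)\,\delta(T+y)\bigr) &= -\tau\Bigl(Y\bigl(\delta(T+y)R\,\delta(T-y) + \delta(T-y)R\,\delta(T+y)\bigr)\Bigr) \\
&= -2\tau\bigl(Y\delta(T)R\,\delta(T)\bigr) + 2\tau\bigl(Y\delta(y)R\,\delta(y)\bigr) \; .
\end{align*}
Altogether,
$$\frac{d}{ds}\tau(aR) = -2\tau\bigl(Y\,\delta(T)(R - V)\delta(T)\bigr) + 2\tau\bigl(Y\,\delta(y)R\,\delta(y)\bigr) - 2C\kappa\,\tau(Y) \; .$$
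Because $W \leq T$, we have $R \geq V$, so that the first term is at most zero. Put $g(s) = \max\{\|E(R_s)\| - \kappa, 0\}$. Applying Lemma \ref{lem.bound} to the second term, we find
$$\frac{d}{ds}\tau(aR_s) \leq 2C g(s)\,\tau(Y) \leq 2C\theta^{-2} g(s)\,\tau(a) \; .$$
The function $g$ is bounded and lower semicontinuous. We integrate from $s_0$ to $s$ and take the supremum over all positive $a \in N \ovt Q$ with $\tau(a) = 1$. This gives $g(s) \leq 2C\theta^{-2}\int_{s_0}^s g(r)\,dr$. By Gronwall's lemma, $g = 0$.
\end{proof}

\begin{lemma}\label{lem.speed}
There is a constant $c > 0$ such that $\vphi_r(y_s^{-1}) \leq y_{s+r}^{-1} + cr$ whenever $0 \leq s \leq s+r \leq t$.
\end{lemma}
\begin{proof}
Write $y = y_s$ and let $Y \in \cD$. We apply \eqref{eq.inverse} to the elements $y$ and $y^{-1}Yy^{-1}$. Together with \eqref{eq.parts} this gives
$$-\tau\bigl(\delta(Y)\delta(y^{-1})\bigr) = \tau\Bigl(Y \, y^{-1}\bigl(\Delta(y) + 2E_\cM(\delta(y)y^{-1}\delta(y))\bigr)y^{-1}\Bigr) \; .$$
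By Lemma \ref{lem.bound} the absolute value is at most $c_1\|Y\|_1$, where $c_1 = \rho^{-2}(C + 2C/\rho)$. So for all $Y \in \cM$ and $r > 0$,
$$\Bigl|\frac{d}{dr}\tau\bigl(Y\vphi_r(y^{-1})\bigr)\Bigr| = \bigl|\tau\bigl(\delta(\vphi_r(Y))\,\delta(y^{-1})\bigr)\bigr| \leq c_1\|Y\|_1 \; .$$
Hence $\|\vphi_r(y_s^{-1}) - y_s^{-1}\| \leq c_1 r$. It remains to note that $\|y_s^{-1} - y_{s+r}^{-1}\| \leq \rho^{-2}(C + 2C\kappa)r$.
\end{proof}

A bound on $E(W_s^{-1})$ does not by itself keep $W_s$ invertible. We therefore push the spectrum of $W_s$ away from zero at $n$ equally spaced times. Lemma \ref{lem.speed} shows that pushes of size $O(1/n)$ suffice, and Lemma \ref{lem.potential} shows that each of them costs only $O(1/n^2)$ in trace.

\subsection*{Proof of Theorem \ref{thm.barrier}}

Let $c$ be given by Lemma \ref{lem.speed}. Put $h = t/n$ and $\eps = 2K^2ch$, where $n$ is so large that $\eps \leq 1$. We construct positive invertible elements $V_0,\ldots,V_n \in \cM$ such that
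\begin{equation}\label{eq.induction}
W_j := V_j^{-1} - y_{jh} \;\;\text{is positive and invertible, and}\;\; E(W_j^{-1}) \leq \kappa \; .
\end{equation}
We start with $V_0 = (y_0 + S^{-1})^{-1}$, for which $W_0^{-1} = S$. Given $V_j$ with $j < n$, we define $W_j' = \max(W_j,\eps)$ by functional calculus and put
$$V_j' = (y_{jh} + W_j')^{-1} \quad\text{and}\quad V_{j+1} = \vphi_h(V_j') \; .$$
Then $E((W_j')^{-1}) \leq \kappa$ and
$$V_j' \leq (y_{jh} + \eps)^{-1} \leq y_{jh}^{-1} - \eps K^{-2} = y_{jh}^{-1} - 2ch \; .$$
For $0 \leq r \leq h$, Lemma \ref{lem.speed} gives
$$\vphi_r(V_j') \leq y_{jh+r}^{-1} - ch \leq (1 - ch\rho)\, y_{jh+r}^{-1} \; .$$
The left hand side is positive and invertible. Taking inverses, we get $\vphi_r(V_j')^{-1} - y_{jh+r} \geq ch\rho^2$. So Lemma \ref{lem.potential} applies to $V_j'$ on the interval $[jh,(j+1)h]$, and $V_{j+1}$ satisfies \eqref{eq.induction}. This completes the construction.

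We have $V_j - V_j' = V_j(W_j' - W_j)V_j'$ and $\|V_j\|,\|V_j'\| \leq \rho^{-1}$. By functional calculus, $0 \leq W_j' - W_j \leq \eps^2 W_j^{-1}$. Hence $\|V_j - V_j'\|_1 \leq \rho^{-2}\eps^2\kappa$. It follows that
$$\|\vphi_t(V_0) - V_n\|_1 = \Bigl\| \sum_{j=0}^{n-1}\vphi_{t-jh}(V_j - V_j') \Bigr\|_1 \leq n\rho^{-2}\eps^2\kappa = \frac{4K^4c^2t^2\kappa}{\rho^2 \, n} \; .$$
By \eqref{eq.induction} we have $V_n \leq y_t^{-1} = x^{-1}$. The element $V_0$ does not depend on $n$, and the positive cone of $\rL^1(\cM)$ is closed. Letting $n \to \infty$, we conclude that $\vphi_t(V_0) \leq x^{-1}$.\hfill\qedsymbol

\section{Deformations that are nowhere uniform give normal functionals}\label{sec.normal}

Fix an amenable von Neumann subalgebra $A \subset pMp$, and write $\overline{a} = (a^*)\op$ for $a \in A$. Put
$$\cB = M \otmin A\op \subset M \ovt A\op \; .$$
Since $A$ is semidiscrete, every $M$-$A$-bimodule defines a representation of $\cB$, see \cite[Theorem 3.8.5]{BO08}. We use Section \ref{sec.barrier} with $Q = A\op$. Note that $\vphi_s$ and $E$ leave $\cB$ invariant.

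For $s \geq 0$, let $\cH_s$ be the Hilbert space $\rL^2(\Mtil)p$ with the representation $(x \ot a\op)\zeta = \al_{\sqrt s}(x)\zeta a$. Denote by $\zeta_s \in \cH_s$ the vector $p$ and by $\Om_s$ the corresponding positive functional. Thus
$$\Om_s(x \ot a\op) = \tau(\vphi_s(x)a) \qquad\text{and}\qquad \Om_{s+r} = \Om_s \circ \vphi_r \; .$$
Let $\lambda$ be the representation of $\cB$ given by the $M$-$A$-bimodule $\rL^2(M) \ot_N \rL^2(M)p$. Let $z \in \cB^{**}$ be the central projection such that $\cB^{**}z$ is the kernel of the normal extension of $\lambda$. A positive functional $\Om$ on $\cB$ comes from a normal functional on $\lambda(\cB)''$ if and only if $\Om(z) = 0$.

\begin{proposition}\label{prop.singular}
For every $s > 0$ and every $x \in M_0 \otalg A\op$ that is positive and invertible in $\cB$,
$$\Om_s(z)^2 \leq \Om_0(x^{-1})\;\Om_{2s}(x) \; .$$
\end{proposition}

The right hand side is the expression that appears in Alberti's formula \cite{Al83} for the transition probability between $\Om_0$ and $\Om_{2s}$.

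\begin{proof}
By the Kaplansky density theorem, take a net of positive invertible contractions $P_i \in \cB$ that converges strongly to $z$ in $\cB^{**}$. The functional $\Om_s \circ E$ sends $y \ot a\op$ to $\tau(E_N(y)a)$. So it is the vector functional of $1 \ot_N p$ in the representation $\lambda$, and $\Om_s(E(P_i)) \to 0$.

Fix $\kappa > 0$ and define
$$h_i = (1 + \kappa^{-2}E(P_i))^{-1/2} \qquad\text{and}\qquad S_i = \kappa^{-1} h_iP_ih_i \; .$$
The $S_i \in \cB$ are positive and invertible, and $E(S_i) = \kappa^{-1}h_iE(P_i)h_i \leq \kappa$. Since $(1 - h_i)^2 \leq \kappa^{-2}E(P_i)$, we have $h_i\zeta_s \to \zeta_s$. As $z$ is central, it follows that
\begin{equation}\label{eq.limit}
\kappa S_i\zeta_s - z\zeta_s = h_iP_i(h_i\zeta_s - \zeta_s) + h_i(P_i\zeta_s - z\zeta_s) + z(h_i\zeta_s - \zeta_s) \to 0 \; .
\end{equation}

Put $T_i = \vphi_s(x) + 2C\kappa s + S_i^{-1}$, where $C$ is the constant of Lemma \ref{lem.bound}. Theorem \ref{thm.barrier} says that $\vphi_s(T_i^{-1}) \leq x^{-1}$. Both sides belong to the C$^*$-algebra $\cB$, so that we may apply $\Om_0$ and get $\Om_s(T_i^{-1}) \leq \Om_0(x^{-1})$. By the Cauchy-Schwarz inequality,
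$$\Om_s(S_i)^2 \leq \Om_s(T_i^{-1})\,\Om_s(S_iT_iS_i) \leq \Om_0(x^{-1})\,\Bigl(\Om_s\bigl(S_i(\vphi_s(x) + 2C\kappa s)S_i\bigr) + \Om_s(S_i)\Bigr) \; .$$
We multiply by $\kappa^2$ and pass to the limit using \eqref{eq.limit}. Since $z\vphi_s(x) \leq \vphi_s(x)$ and $\Om_s(z) \leq 1$, we find
$$\Om_s(z)^2 \leq \Om_0(x^{-1})\,\bigl(\Om_{2s}(x) + 2C\kappa s + \kappa\bigr) \; .$$
The constant $C$ only depends on $x$, and we let $\kappa \to 0$.
\end{proof}

\begin{proposition}\label{prop.normal}
Assume that there is no nonzero projection $q \in pMp$ for which $(A)_1q$ is rigid. Then $\Om_s(z) = 0$ for all $s > 0$.
\end{proposition}
\begin{proof}
Fix $s,\eps > 0$. By Lemma \ref{lem.rigid}.2 there is a convex combination $w = \sum_j c_j \, a_j \ot \overline{a_j}$, with $a_j \in \cU(A)$, such that
$$\Om_{2s}(w^*w) = \Bigl\|\sum_j c_j\,\al_{\sqrt{2s}}(a_j)a_j^*\Bigr\|_2^2 \leq \eps \; .$$
Put $x = \eps + w^*w$, so that $\Om_{2s}(x) \leq 2\eps$. Since $w\zeta_0 = \zeta_0 = w^*\zeta_0$, we have $\Om_0(x^{-1}) \leq 1$.

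Choose contractions $a_{j,n} \in M_0$ that converge $*$-strongly to $a_j$. Put $w_n = \sum_j c_j\,a_{j,n} \ot \overline{a_j}$ and $x_n = \eps + w_n^*w_n$. The left actions of $M$ on $\cH_0$ and $\cH_{2s}$ are normal. So $x_n \to x$ and $x_n^{-1} \to x^{-1}$ strongly on both spaces. Applying Proposition \ref{prop.singular} to $x_n$ and letting $n \to \infty$, we get $\Om_s(z)^2 \leq 2\eps$.
\end{proof}

\section{Deformations are uniform on amenable subalgebras with a large normalizer}\label{sec.gap}

\begin{theorem}\label{thm.uniform}
Let $A \subset pMp$ be an amenable von Neumann subalgebra whose normalizer $P$ is strongly nonamenable relative to $N$. Then $(A)_1$ is rigid.
\end{theorem}

Given Proposition \ref{prop.normal}, the proof is an adaptation of the spectral gap argument of \cite{OP07,Si10}, in the relative form developed in \cite{PV11}.

\begin{proof}
Let $q \in \cZ(P)$ be given by Lemma \ref{lem.rigid}.1 and suppose that $q \neq p$. The normalizer of $A(p-q)$ contains $P(p-q)$ and is thus still strongly nonamenable relative to $N$. Replacing $A$ by $A(p-q)$, we may assume that $p \neq 0$ and $q = 0$. We reach a contradiction by proving that $(A)_1$ is rigid. Denote by $\cG$ the group of unitaries in $pMp$ that normalize $A$. For $u \in \cG$, put $\hat u = u + 1 - p \in \cU(M)$.

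{\bf Step 1. Two von Neumann algebras.} On $\cK = \rL^2(\Mtil) \ot_N \rL^2(M)p$, let $\cNtil$ be the von Neumann algebra generated by the left action of $\Mtil$ and the right action of $A$. Let $\cN \subset \cNtil$ be generated by $M$ and the right action of $A$. Denote by $e$ the projection onto $\rL^2(M) \ot_N \rL^2(M)p$. Then $e$ commutes with $\cN$, and
$$e\cNtil e = \cN e = \lambda(\cB)'' \; .$$
Since $D$ commutes with $N$, it acts on the first leg of $\cK$ by right multiplication. This action commutes with $\cNtil$, and $e\cK$ is cyclic for it. So $e\cK$ is separating for $\cNtil$. Consequently $\cN \cong \lambda(\cB)''$, and the formula $eTe = \cE(T)e$ defines a faithful normal conditional expectation $\cE : \cNtil \to \cN$. It satisfies $\cE(xa\op) = E_M(x)a\op$.

The unitaries $\al_t \ot 1$ on $\cK$ extend $\al_t$ to automorphisms of $\cNtil$ that fix $A\op$. For $u \in \cG$, right multiplication by $u^*$ on $\cK$ implements an automorphism $\theta_u$ of $\cNtil$ that fixes $\Mtil$ and sends $a\op$ to $(uau^*)\op$. It commutes with $\al_t$ and with $\cE$.

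Let $s > 0$. By Proposition \ref{prop.normal} we may view $\Om_s$ as a normal functional on $\cN$. We extend it to $\cNtil$ by composing with $\cE$. Its restriction to $\Mtil$ is $x \mapsto \tau(x\vphi_s(p))$, which is dominated by $\tau$. On $\cB$, the functional $\Om_s \circ \Ad\hat u \circ \theta_u$ is given by the vector $\al_{\sqrt s}(\hat u^*)u \in \cH_s$. This vector is at distance at most $\|\al_{\sqrt s}(\hat u) - \hat u\|_2$ from $\zeta_s$. Hence, in the predual of $\cNtil$,
\begin{equation}\label{eq.invariant}
\lim_{s \to 0}\|\Om_s \circ \Ad\hat u \circ \theta_u - \Om_s\| = 0 \quad\text{for all}\;\; u \in \cG \; .
\end{equation}

{\bf Step 2. Almost invariant vectors.} Represent $\cNtil$ in standard form on $\rL^2(\cNtil)$, with conjugation $J$, see \cite{Ha75}. Let $V_t$ and $U_u$ be the canonical implementations of $\al_t$ and $\theta_u$. Put $Y_u = J\hat uJU_u$. Then $Y_u$ commutes with $\Mtil$, and $\hat uY_u$ is the canonical implementation of $\Ad\hat u \circ \theta_u$.

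The expectation $\cE$ identifies $\rL^2(\cN)$ with a subspace of $\rL^2(\cNtil)$ that is cyclic for $\cNtil$. The projection $f$ onto this subspace satisfies $fTf = \cE(T)f$. It commutes with $\cN$, $J$ and $U_u$, and hence with $Y_u$.

Let $\xi_s$ be the vector in the positive cone that implements $\Om_s$. For $s,t > 0$ put
$$\xi_{s,t} = V_t\xi_s \qquad\text{and}\qquad \eta_{s,t} = (1-f)\xi_{s,t} \; .$$
Each of the vectors $\xi = \xi_{s,t}$ and $\xi = U_u\xi_{s,t}$ lies in the positive cone and implements a functional that is dominated by $\tau$ on $\Mtil$. So
\begin{equation}\label{eq.bounded}
\|x\xi\| = \|JxJ\xi\| \leq \|x\|_2 \quad\text{for all}\;\; x \in \Mtil \; .
\end{equation}
Since $V_t\hat uY_uV_t^* = \al_t(\hat u)J\al_t(\hat u)JU_u$, we deduce that
$$\|\hat uY_u\xi_{s,t} - \xi_{s,t}\| \leq 2\|\al_t(\hat u) - \hat u\|_2 + \|\hat uY_u\xi_s - \xi_s\| \; .$$
By \eqref{eq.invariant} and the Powers-St{\o}rmer inequality, the last term tends to zero as $s \to 0$. Therefore
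\begin{equation}\label{eq.eta}
\lim_{(s,t) \to (0,0)}\|\hat uY_u\eta_{s,t} - \eta_{s,t}\| = 0 \quad\text{for all}\;\; u \in \cG \; .
\end{equation}

{\bf\boldmath Step 3. We have $\|\eta_{s,t}\| \to 0$ as $(s,t) \to (0,0)$.} Because $fxf = E_M(x)f$ for $x \in \Mtil$, the map $x \ot \xi \mapsto x\xi$ is an isometry of $\rL^2(\Mtil) \ot_M \rL^2(\cN)$ into $\rL^2(\cNtil)$. It is surjective by cyclicity. It identifies
$$(1-f)\rL^2(\cNtil) = \rL^2(\Mtil \ominus M) \ot_M \rL^2(\cN) \; ,$$
and $Y_u$ acts on the second leg only.

Let $\langle M,e_N \rangle$ act on the first leg of the right hand side of \eqref{eq.coarse}, and compress to $\rL^2(\Mtil \ominus M)$. The resulting operators commute with the right action of $M$. In this way we obtain a unital completely positive map $\Psi$ from $\langle M,e_N\rangle$ to the operators on $(1-f)\rL^2(\cNtil)$. It is $M$-bimodular and its range commutes with every $Y_u$.

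Suppose that $\eta_n = \eta_{s_n,t_n}$ is bounded away from zero in norm for a sequence $(s_n,t_n) \to (0,0)$. Let $\Phi$ be a weak$^*$ limit point of the functionals $T \mapsto \langle\Psi(T)\eta_n,\eta_n\rangle$. Then $\Phi(1) > 0$. Since $f$ commutes with $M$, \eqref{eq.bounded} gives $\Phi|_M \leq \tau$. Also $\Phi(1-p) = 0$, because
$$\|(1-p)\xi_{s,t}\|^2 = \tau(\vphi_{s+t^2}(1-p)\,p) \to 0 \; .$$
By \eqref{eq.eta}, $\Phi$ is invariant under $\Ad\hat u$ for all $u \in \cG$. As $\Phi|_M \leq \tau$, the Cauchy-Schwarz inequality shows that the restriction of $\Phi$ to $p\langle M,e_N\rangle p$ is $P$-central. This restriction is nonzero and is normal on $pMp$, contradicting the assumption on $P$.

{\bf Step 4. Conclusion.} Let $\eps > 0$. Take $t_0 > 0$ such that $\|\eta_{s,t}\| \leq \eps$ for all $0 < s,t < t_0$. Fix $0 < t < t_0$ and $a \in \cU(A)$. The contraction $T = \al_t(a)\overline{a} \in \cNtil$ satisfies
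$$\|T\xi_{s,t} - \xi_{s,t}\| = \|a\overline{a}\,\xi_s - \xi_s\| = \|\al_{\sqrt s}(a)a^* - p\|_2 \to 0 \quad\text{as}\;\; s \to 0 \; .$$
We have $fTf = f\,\overline{a}\,\vphi_{t^2}(a)$, so that $\|fTf\xi_{s,t}\| \leq \|\vphi_{t^2}(a)\|_2$ by \eqref{eq.bounded}. Hence, for $s < t_0$,
$$\|p\|_2 = \|\xi_{s,t}\| \leq \|fT\xi_{s,t}\| + \eps + \|T\xi_{s,t} - \xi_{s,t}\| \leq \|\vphi_{t^2}(a)\|_2 + 2\eps + \|T\xi_{s,t} - \xi_{s,t}\| \; .$$
Letting $s \to 0$ gives $\|\vphi_{t^2}(a)\|_2 \geq \|a\|_2 - 2\eps$. By \eqref{eq.transversal} we get $\|\al_t(a) - a\|_2^2 \leq 8\eps$ for all $a \in \cU(A)$ and $|t| < t_0$. So $\cU(A)$ is rigid, and hence so is $(A)_1$. This is the contradiction we were looking for.
\end{proof}

\section{Proof of Theorems \ref{thm.main} to \ref{thm.solid}}

The following statement collects what we have proven in both settings.

\begin{theorem}\label{thm.meta}
Let $N \subset M$ be as in setting {\rm (G)} or {\rm (R)}, and assume that $\betti > 0$. If $p \in M$ is a nonzero projection and $A \subset pMp$ is regular and amenable, then $A \prec N$.
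\end{theorem}
\begin{proof}
Lemma \ref{lem.cocycle} provides a cocycle that is not inner. By Lemma \ref{lem.notrigid} the normalizer $pMp$ of $A$ is strongly nonamenable relative to $N$. So $(A)_1$ is rigid by Theorem \ref{thm.uniform}. If $A \not\prec N$, Lemma \ref{lem.rigid}.3 implies that $(pMp)_1$ is rigid. This contradicts Lemma \ref{lem.notrigid}.
\end{proof}

\subsection*{Proof of Theorems \ref{thm.main} and \ref{thm.uniquecartan}}

Theorem \ref{thm.main} is Theorem \ref{thm.meta} in setting (G).

Let $\Gamma = \Gamma_1 \times \cdots \times \Gamma_n$ with $n \geq 1$ and $\betti(\Gamma_i) > 0$ for all $i$. Assume that $B \rtimes \Gamma$ is a factor and that $A \subset B \rtimes \Gamma$ is regular and amenable. We apply Theorem \ref{thm.main} to the kernel of each projection $\Gamma \to \Gamma_i$. These kernels have trivial intersection, so that Theorem \ref{thm.intertwining}.2 yields
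\begin{equation}\label{eq.product}
A \prec B \; .
\end{equation}
For $B = \rL^\infty(X)$, Theorem \ref{thm.uniquecartan} now follows from Theorem \ref{thm.intertwining}.1.\hfill\qedsymbol

\subsection*{Proof of Theorem \ref{thm.eqrel}}

The uniqueness follows from Theorem \ref{thm.meta} in setting (R) and Theorem \ref{thm.intertwining}.1. Given two Cartan subalgebras of a II$_1$ factor, either both equivalence relations have vanishing first $\ell^2$-Betti number, or the subalgebras are conjugate and the relations are isomorphic. In both cases the two numbers agree.

Finally, the amplification $M^t$ has a Cartan subalgebra with equivalence relation $\cR^t$, and $\betti(\cR^t) = \betti(\cR)/t$ by \cite{Ga01}. So if $0 < \betti(\cR) < \infty$ and $M^t \cong M$, then $t = 1$.\hfill\qedsymbol

\subsection*{Proof of Theorem \ref{thm.nocartan}}

A diffuse algebra $A$ never satisfies $A \prec \C 1$. So the first statement follows from \eqref{eq.product} with $B = \C 1$. If $A \subset B \ovt \rL\Gamma$ is a Cartan subalgebra, \eqref{eq.product} for the trivial action gives $A \prec B \ot 1$. Then $1 \ot \rL\Gamma \prec A$ by Theorem \ref{thm.intertwining}.3. This is impossible, because $\rL\Gamma$ is a II$_1$ factor and $A$ is abelian.\hfill\qedsymbol

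\subsection*{Proof of Theorem \ref{thm.solid}}

Put $M = L = \rL\Gamma$ and $N = \C 1$. Let $b : \Gamma \to \ell^2(\Gamma)^{\oplus\infty}$ be a proper $1$-cocycle. The Gaussian deformation of paragraph \ref{subsec.gauss} makes sense for $b$, and \eqref{eq.coarse} still holds. We claim that Theorem \ref{thm.uniform} remains valid. In its proof, the assumption that $b$ takes values in $L$ was only needed for Lemma \ref{lem.bound}, and this lemma only served to prove Proposition \ref{prop.singular}. So it suffices to extend that proposition.

Multiplying each component of $b$ on the right by a suitable sequence of projections in $L$ with sum $1$, we find cocycles $b_k : \Gamma \to L$ such that $\|b(g)\|^2 = \sum_k\|b_k(g)\|_2^2$. Lemma \ref{lem.bound} holds for $b_1 \oplus \cdots \oplus b_n$, the function $F$ in its proof being replaced by a sum of $n$ such functions. So Proposition \ref{prop.singular} holds for the corresponding functionals $\Om_s^n$.

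We have $\Om_s = \Om_s^n \circ (\psi \ot \id)$, where $\psi$ is the normal unital completely positive multiplier by $\exp(-s\sum_{k > n}\|b_k(g)\|_2^2)$. In the present case $\lambda(\cB)'' = M \ovt A\op$. Composing the normal part of $\Om_s^n$ with $\psi \ot \id$, we thus obtain a normal positive functional of the same mass that is dominated by $\Om_s$. Hence, for $x$ as in Proposition \ref{prop.singular},
$$\Om_s(z)^2 \leq \Om_s^n(z)^2 \leq \Om_0(x^{-1})\,\Om_{2s}^n(x) \to \Om_0(x^{-1})\,\Om_{2s}(x) \quad\text{as}\;\; n \to \infty \; .$$
This proves the claim.

Let $A \subset M$ be diffuse and amenable, and suppose that its normalizer $P$ is nonamenable. Take a nonzero projection $p \in \cZ(P)$ such that $Pp$ has no amenable direct summand. By the claim, $(Ap)_1$ is rigid. Choose unitaries $a_n \in Ap$ that tend to zero weakly. Since $b$ is proper, $\vphi_t$ is a compact operator on $\rL^2(M)$. So $\|\vphi_t(a_n)\|_2 \to 0$ for every $t > 0$, contradicting the rigidity of $(Ap)_1$.\hfill\qedsymbol

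\end{document}
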